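\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Failure of unique continuation]{Failure of Unique Continuation for Nonlinear Schr\"odinger Evolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge2$ we construct nonzero smooth solutions of finite energy of $i\partial_tu+\Delta u=\pm|u|^{2m}u$ which vanish, during a whole interval of time, in a cone of any prescribed opening less than $\pi$. Thus unique continuation from open sets, which holds for free waves and in one dimension, is false for the cubic Schr\"odinger equation. It also follows that the half-space in the uniqueness theorems from two times cannot be replaced by any smaller cone.
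\end{abstract}
\maketitle

\section{Introduction}

This paper deals with unique continuation for the semi-linear equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\mu|u|^{2m}u,\qquad (x,t)\in\R^n\times[0,1],\quad \mu=\pm1,\quad m\in\Z^+,
\end{equation}
and for the linear equation
\begin{equation}\label{lin}
\partial_tu=i(\Delta u+V(x,t)u).
\end{equation}
The problem is to decide where a solution has to be known in order to be determined everywhere.

For free waves there are two kinds of answers. By Holmgren's theorem, a solution in $C([0,1]:L^2)$ which vanishes in an open subset of space-time is zero. On the other hand, the formula
\[
e^{it\Delta}u_0(x)=(2it)^{-n/2}e^{i|x|^2/4t}\,\widehat{e^{i|\cdot|^2/4t}u_0}\,(x/2t)
\]
turns every uncertainty principle into a uniqueness theorem from two times.

Results of the second kind have been carried over to \eqref{nls} and \eqref{lin}. Escauriaza, Kenig, Ponce and Vega did this for Hardy's principle in \cite{EKPVh} and for Morgan's in \cite{EKPVm}. They showed in particular that decay in one variable suffices.

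\begin{theoremA}[{\cite{EKPVm}}]
Let $1<a<2$ and $1/a+1/a'=1$. There is $N_a>0$ with the following property. Let $u\in C([0,1]:L^2)$ solve \eqref{lin}, where
\begin{equation}\label{V}
V\in L^\infty(\R^n\times[0,1]),\qquad \lim_{R\to\infty}\|V\|_{L^1([0,1]:L^\infty(|x|>R))}=0 .
\end{equation}
If $e^{\alpha^a|x_1|^a/a}u(0)$ and $e^{\beta^{a'}|x_1|^{a'}/a'}u(1)$ are in $L^2$, with $\alpha,\beta>0$ and $\alpha\beta>N_a$, then $u\equiv0$.
\end{theoremA}

This applies to the difference of two regular solutions of \eqref{nls}. For exact vanishing, the work of Zhang \cite{Z}, Bourgain \cite{B} and Kenig, Ponce and Vega \cite{KPV} led to a theorem of Ionescu and Kenig. We state it for solutions with values in $H^\infty=\bigcap_kH^k(\R^n)$.

\begin{theoremB}[{\cite{IK}}]
If $u_1,u_2\in C([0,1]:H^\infty)$ solve \eqref{nls} and agree in $\{x_1>0\}\times\{0,1\}$, then $u_1\equiv u_2$.
\end{theoremB}

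See the survey \cite{EKPVs}, and \cite{KPVpw,SWZZ,JPR,FS} for later developments.

Much less is known about results of the first kind, that is, about the following question:

\smallskip
\noindent\emph{If a smooth solution of \eqref{nls} vanishes in an open subset of space-time, is it zero?}
\smallskip

\noindent The answer is yes when $n=1$ \cite{I,Z}. In higher dimensions the Carleman estimates of Isakov \cite{I} propagate zeros from the outside of a ball to the inside, but not in the opposite direction. Zeros of solutions of \eqref{lin} do propagate in all directions when $V$ is analytic in time \cite{RZ}, or of Gevrey class 2 in time \cite{FLL}. For nonlinear equations on compact manifolds, unique continuation from a given open set is a hypothesis in the stabilization theorems of \cite{DGL,La}. It was recently obtained under the geometric control condition \cite{Lo}.

In the negative direction, there are local counterexamples for linear equations with smooth complex potentials \cite{LZ,AB}. M\'etivier \cite{M} built analytic nonlinear systems for which Holmgren's theorem fails. In these examples the equation is designed to fit the solution, and no such freedom is available in \eqref{nls}. To our knowledge the question was open for every $n\ge2$ and every $m$.

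We answer it in the negative, and the set where the solution vanishes can be almost a half-space. Let
\[
\Gamma_\theta=\{x\in\R^n:\ x_1>|x|\cos(\theta/2)\}
\]
be the cone of opening $\theta$. The main result is the following.

\begin{theorem}\label{main}
Let $n\ge2$, $m\in\Z^+$, $\mu=\pm1$ and $0<\theta<\pi$. Given $k\in\Z^+$ and $\epsilon>0$, there is a solution $u\in C^\infty([0,1]:H^\infty)$ of \eqref{nls} such that
\[
u=0\quad\text{in }\ \Gamma_\theta\times[0,1],\qquad 0<\sup_{[0,1]}\|u(t)\|_{H^k}<\epsilon .
\]
\end{theorem}

\begin{corollary}\label{c1}
Let $n\ge2$. For every bounded set $\Omega\subset\R^n$ and every $T>0$, the equation in \eqref{nls} has a nonzero solution in $C^\infty([0,T]:H^\infty)$ which vanishes in $\Omega\times[0,T]$.
\end{corollary}

Together with Theorem B, Theorem \ref{main} determines the cones from which uniqueness holds.

\begin{corollary}\label{c2}
Let $n\ge2$ and $0<\theta\le\pi$. For solutions of \eqref{nls} in $C([0,1]:H^\infty)$ the following are equivalent.
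\begin{enumerate}
\item[(a)] $\theta=\pi$.
\item[(b)] Two solutions which agree in $\Gamma_\theta\times\{0,1\}$ are equal.
\item[(c)] A solution which vanishes in $\Gamma_\theta\times[0,1]$ is zero.
\end{enumerate}
\end{corollary}

It also shows that no condition of Hardy or Morgan type can be localized to a smaller cone.

\begin{corollary}\label{c3}
For $n\ge2$ and $0<\theta<\pi$ there is a smooth real potential $V$, of either sign and satisfying \eqref{V}, for which \eqref{lin} has a nonzero solution in $C^\infty([0,1]:H^\infty)$ vanishing in $\Gamma_\theta\times[0,1]$.
\end{corollary}

\underline{Remarks} (i) The solution is built in infinitely many layers which accumulate at the boundary of a convex set. Cutting it off in one layer produces an error $f$. We fill the layer with collisions of fast Gaussian packets that travel tangentially and so miss the convex set. Through the nonlinearity each collision acts as a point source, and these sources cancel $f$ in a weak norm. This is enough, because there is a right inverse of $i\partial_t+\Delta$ which, seen from the next layer, has a smooth kernel. What remains is a smaller error in the next layer.

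(ii) Several of these ideas have a history. Integrating forward or backward in time according to the direction of the frequency is the idea behind the lemma of \cite{KPV} on which Theorem A rests. Nonlinear interactions were used as artificial point sources by Kurylev, Lassas and Uhlmann \cite{KLU}. Cancelling a low frequency error by interactions of high frequencies is the principle of convex integration \cite{DS}, and of Christ's examples of non-uniqueness below $L^2$ \cite{C}. Accumulating layers are used in the linear counterexamples \cite{LZ,AB}.

(iii) The cubic equation in the plane needs an extra argument. The tangential directions then form a line, on which the cubic equation has only trivial resonances. We use the second Picard iterate and collisions of five packets whose velocities are slightly tilted.

(iv) We do not treat non-integer $m$, and we do not know whether the interval $[0,1]$ can be replaced by $\R$.

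\smallskip
Section 2 contains the linear estimates and section 3 the construction of the collisions. Theorem \ref{main} is proved in section 4 when $(n,m)\ne(2,1)$, and in section 5 in the remaining case. The corollaries are deduced in section 6. Two algebraic lemmas are proved in the Appendix.

\section{Proof of Theorem \ref{main}: Linear estimates}

We write $P=i\partial_t+\Delta$, $\N(u)=\mu|u|^{2m}u$, $\jp x=(1+|x|^2)^{1/2}$ and $\|F\|_{k'}=\sup_{[0,1]}\|F(t)\|_{H^{k'}}$. We may assume $k\ge n+2$.

The construction has levels, indexed by the integers $q\ge q_0$, where $q_0$ is large. At level $q$ we put
\[
h=h_q=2^{-q},\qquad \delta=(5q)^{-2}.
\]
The constants $c,C>0$ may depend on the number of derivatives involved, but never on $q$ or $q_0$. The notation $X\lesssim Y$ means $X\le Cq^CY$.

Let $\kappa=\cos(\theta/2)\in(0,1)$, and define
\[
p(x)=\big(\kappa-x_1/\jp x\big)^{-1}\ \text{ if } x_1<\kappa\jp x,\qquad p(x)=\infty\ \text{ otherwise}.
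\]
The set $\{p=\infty\}$ contains $\Gamma_\theta+\frac{\kappa}{1-\kappa}e_1$. By translation invariance it suffices to find a solution which vanishes on this set.

Fix a smooth nondecreasing function $\eta$ with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[\frac18,\infty]$. Set $\zeta_a=\eta(p-a)$, so that $|\partial^\alpha\zeta_a|\le Ca^{2|\alpha|}$ for $a\ge1$. Let
\[
S_q=\{q\le p\le q+\tfrac18\},\qquad \psi_{q_0}=1-\zeta_{q_0+1/2},\qquad \psi_q=\zeta_{q-1/2}-\zeta_{q+1/2}\quad(q>q_0).
\]
Then $\sum\psi_q=1$ on $\{p<\infty\}$, $\psi_q=1$ on $S_q$, and $\psi_q=0$ on $S_r$ for $r>q$. The support of $\psi_q$ lies in $\{p\le q+\frac58\}$, and also in $\{p\ge q-\frac12\}$ if $q>q_0$.

\begin{lemma}\label{sep}
Let $a\in[q,q+\frac34]$, $\beta=\kappa-\frac12\big(\frac1a+\frac1{a+1/4}\big)$ and $\nu_a(y)=\frac12\big(\beta y/\jp y-e_1\big)$. Then $0<|\nu_a|\le1$ and
\[
(y-x)\cdot\nu_a(y)\ge\delta\,(\jp x+\jp y)\qquad\text{if }\ p(y)\le a,\quad p(x)\ge a+\tfrac14 .
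\]
\end{lemma}

\begin{proof}
For $q_0$ large we have $0<\beta<1$ and $\frac1a-\frac1{a+1/4}\ge4\delta$. The function $\Phi(x)=\beta\jp x-x_1$ is convex, $\Phi(y)\ge2\delta\jp y$ and $\Phi(x)\le-2\delta\jp x$. Now use $(y-x)\cdot\nabla\Phi(y)\ge\Phi(y)-\Phi(x)$.
\end{proof}

Given $N\ge1$, call $\phi(y,s)$ an \emph{$N$-test function} on $\R^n\times[0,1]$ if it is $1$-Lipschitz in $s$ and $|\partial_y^\alpha\phi|\le\jp y^{-n-1}$ for $|\alpha|\le N$. Define
\[
\|F\|_{*,N}=\sup_\phi\Big|\int_0^1\!\!\int F\phi\,dy\,ds\Big|\le C\|F\|_{L^\infty}.
\]

\begin{lemma}\label{green}
For each $q$ there is a linear operator $G_q$ on $C([0,1]:L^2)$ such that:
\begin{enumerate}
\item[(i)] $PG_qF=F$, and $\|G_qF\|_{k'}\lesssim\|F\|_{k'}$ for every integer $k'\ge0$.
\item[(ii)] If $F$ is supported in $\{p\le q+\frac58\}$, then for all $N$ and $\alpha$,
\[
|\partial_x^\alpha G_qF(x,t)|\lesssim\jp x^{-n-1}\|F\|_{*,N}\qquad\text{when } p(x)>q+1 .
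\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth partition of unity on the closed unit ball, subordinate to $O(\delta^{-n})$ balls of radius $\delta/2$, and compose it with $y\mapsto y/\jp y$. This gives a partition of unity $\{\chi_\iota\}$ on $\R^n$ with $|\partial^\alpha\chi_\iota|\lesssim1$. Let $\nu_\iota$ be the value of $\nu_{q+3/4}$ at a point of $\supp\chi_\iota$. On this support $|\nu_{q+3/4}-\nu_\iota|\le\delta/2$. So, with $R=\jp x+\jp y$, Lemma \ref{sep} gives
\begin{equation}\label{sect}
(y-x)\cdot\nu_\iota\ge\delta R/2\qquad\text{if }\ y\in\supp\chi_\iota,\quad p(y)\le q+\tfrac34,\quad p(x)\ge q+1 .
\end{equation}
Let $\vartheta_\iota(\xi)=\eta\big(\frac{\xi\cdot\nu_\iota}{\delta\jp\xi}+\frac1{16}\big)$, and define $G_qF=\sum_\iota E_\iota(\chi_\iota F)$, where
\[
E_\iota F(t)=-i\int_0^te^{i(t-s)\Delta}\vartheta_\iota(D)F(s)\,ds+i\int_t^1e^{i(t-s)\Delta}(1-\vartheta_\iota(D))F(s)\,ds .
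\]
Each $E_\iota$ is a right inverse of $P$, commutes with translations in $x$, and maps $L^1_tL^2_x$ into $L^\infty_tL^2_x$ with norm at most $1$. This proves (i).

The kernel of $E_\iota$ is $K(x-y,t-s)$, where
\[
K(z,\tau)=(2\pi)^{-n}\int e^{i(z\cdot\xi-\tau|\xi|^2)}a_\pm(\xi)\,d\xi\quad(\pm\tau>0),\qquad a_+=-i\vartheta_\iota,\quad a_-=i(1-\vartheta_\iota).
\]
Let $z=x-y$ with $x,y$ as in \eqref{sect}, and let $|\tau|\le1$. On the support of the integrand, $\tau\,\xi\cdot\nu_\iota\ge-\delta|\tau|\jp\xi/16$. If $|\tau|\jp\xi\le2R$, it follows that $-\nu_\iota\cdot(z-2\tau\xi)\ge\delta R/4$. Otherwise $|z-2\tau\xi|\ge2|\tau|\jp\xi-2R\ge|\tau|\jp\xi$. In both cases
\[
|z-2\tau\xi|\ge c\,\delta\,(R+|\tau|\jp\xi).
\]
Since $|\partial^\alpha a_\pm|\le C(\delta\jp\xi)^{-|\alpha|}$, each integration by parts in $\xi$ gains a factor $(\delta^2R\jp\xi)^{-1}$. Hence
\[
|\partial_z^\alpha\partial_\tau^jK(z,\tau)|\lesssim R^{-2n-2},\qquad 0<|\tau|\le1,
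\]
for all $\alpha$ and $j$. The jump of $K$ at $\tau=0$ is $-i$ times the Dirac mass at $z=0$. Here $z\neq0$, so $\partial_z^\alpha K$ is Lipschitz across $\tau=0$. Therefore, for $p(x)>q+1$,
\[
(y,s)\mapsto\jp x^{n+1}\,\partial_x^\alpha K(x-y,t-s)\,\chi_\iota(y)\,(1-\zeta_{q+5/8}(y))
\]
is $Cq^C$ times an $N$-test function. As $1-\zeta_{q+5/8}=1$ on $\supp F$, (ii) follows.
\end{proof}

\section{Proof of Theorem \ref{main}: Collisions of wave packets}

In this section and the next $(n,m)\ne(2,1)$ and $d=2m+1$. Write $v^*=(1,-1,\dots,-1,1)\in\Z^d$. The following lemma is proved in the Appendix.

\begin{lemma}\label{conf}
There are $\omega_0,\dots,\omega_{d-1}\in\R^{n-1}$ with
\begin{equation}\label{res}
\sum_l(-1)^l\omega_l=0,\qquad\sum_l(-1)^l|\omega_l|^2=0,
\end{equation}
such that the only $v\in\Z^d$ with $\sum v_l\omega_l=0$ are the multiples of $v^*$. In particular, the $\omega_l$ are distinct and nonzero.
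\end{lemma}

Divide $[-h^{-1},h^{-1}]^n\times[0,1]$ into cubes of side $h$. Let $Q_j$, $j\in J_q$, be those which meet $S_q\times[0,1]$. We take the index sets $J_q$ disjoint. For $q_0$ large, $1\le\#J_q\le2^nh^{-2n-1}$.

Choose $(y_j,s_j)\in Q_j$ with $y_j\in S_q$ and with $s_j$ the midpoint of the time interval of $Q_j$. Let $\nu_j=\nu_{q+1/8}(y_j)$, and let $O_j$ be a linear isometry of $\R^{n-1}$ onto $\nu_j^\perp$. The frequencies of the $j$-th collision are
\[
\xi_{j,l}=\lambda_jO_j\omega_l,\qquad \lambda_j\in[\Lambda_q,2\Lambda_q],\qquad\Lambda_q=h^{-L},\qquad L=(2n+1)(d-1)+d+2 .
\]

\begin{lemma}\label{sidon}
The $\lambda_j$ can be chosen with the following property. Let $\Xi=\sum_{j,l}v^j_l\xi_{j,l}$ involve only levels $\ge q$, where $v^j\in\Z^d$ and $0<\sum_{j,l}|v^j_l|\le d$. Then either $v^j=\pm v^*$ for some $j$, or $|\Xi|\ge h_q^{-d-1}$.
\end{lemma}

\begin{proof}
Order the indices by increasing level and choose the $\lambda_j$ one at a time. For $j\in J_q$ we require
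\[
\Big|\lambda_jO_j\sum_lv_l\omega_l+\Xi'\Big|\ge h^{-d-1}
\]
for every $v\ne\pm v^*$ with $0<\sum|v_l|\le d$, and every signed sum $\Xi'$, possibly empty, of at most $d-1$ earlier frequencies. Since $|\sum v_l\omega_l|\ge c$, each condition excludes an interval of length at most $Ch^{-d-1}$. There are at most $Ch^{-(2n+1)(d-1)}$ conditions. The excluded set thus has measure at most $Ch\Lambda_q<\Lambda_q$, and a choice is possible. Given $\Xi$, apply the condition for the last $j$ with $v^j\ne0$.
\end{proof}

For $j\in J_q$, with $\tau=t-s_j$ and $\xi=\xi_{j,l}$, define the free Gaussian packet
\[
w_{j,l}=e^{i\xi\cdot(x-y_j)-i\tau|\xi|^2}\,b_{j,l},\qquad b_{j,l}=\Big(1+\frac{i\tau}{h^2}\Big)^{-n/2}\exp\Big(-\frac{|x-y_j-2\tau\xi|^2}{4(h^2+i\tau)}\Big).
\]
Then $Pw_{j,l}=0$. The Fourier transform of the envelope $b_{j,l}$ has modulus $ch^ne^{-h^2|\cdot|^2}$, so
\begin{equation}\label{env}
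\|\partial_x^\alpha b_{j,l}(t)\|_{L^\infty}\le Ch^{-|\alpha|},\qquad\|\partial_x^\alpha b_{j,l}(t)\|_{L^2}=C_\alpha h^{n/2-|\alpha|}.
\end{equation}
Set
\[
\Pi_j=w_{j,0}\,\overline{w_{j,1}}\,w_{j,2}\cdots w_{j,d-1},\qquad I_j=\int_0^1\!\!\int\Pi_j\,dx\,dt .
\]
The next lemma says that the packets miss the deeper layers, and that $\Pi_j$ acts as a point mass.

\begin{lemma}\label{pack}
Let $j\in J_q$.
\begin{enumerate}
\item[(i)] If $p(x)\ge q+\frac38$ and $t\in[0,1]$, then $|\partial_x^\alpha w_{j,l}(x,t)|\le Ce^{-2^q}\jp x^{-n-1}$.
\item[(ii)] $ch^{n+1}\le\lambda_j|I_j|\le Ch^{n+1}$, and for every Lipschitz function $\phi$,
\[
\Big|I_j^{-1}\int_0^1\!\!\int\Pi_j\phi\,dx\,dt-\phi(y_j,s_j)\Big|\le Ch\,\|\nabla_{x,t}\phi\|_{L^\infty}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $X=x-y_j-2\tau\xi$ and $R=\jp x+\jp{y_j}$. Of the tangency of $\xi$ we use only
\begin{equation}\label{tilt}
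|\xi\cdot\nu_j|\le\delta|\xi|/4 .
\end{equation}
By Lemma \ref{sep}, $|X|\ge-X\cdot\nu_j\ge\delta R-\delta|\tau||\xi|/2$. Also $|X|\ge2|\tau||\xi|-R$. Hence $|X|\ge\delta(R+|\tau||\xi|)/4$.

Now $|w_{j,l}|\le e^{-|X|^2/4\sigma^2}$ with $\sigma^2=h^2+\tau^2h^{-2}$. We have $\sigma\le2/h$, and $\sigma\le h(1+|\tau||\xi|)$ because $|\xi|\ge h^{-2}$. Thus
\[
|w_{j,l}|\le e^{-c\delta^2h^{-2}}\,e^{-c\delta^2h^2R^2}.
\]
Differentiation only adds factors which are polynomial in $R$ and $1/h$. Since $\delta^2h^{-2}=4^q/(5q)^4$, (i) follows.

(ii) Put $x-y_j=hY$, $\tau=hT/\lambda_j$ and $\gamma=1/(h\lambda_j)\le h$. Then
\[
b_{j,l}=(1+i\gamma T)^{-n/2}\exp\Big(-\frac{|Y-2TO_j\omega_l|^2}{4(1+i\gamma T)}\Big).
\]
The $\omega_l$ are distinct. So if $b$ is a product of two or more different envelopes of this collision, some possibly conjugated, then
\begin{equation}\label{prod}
|\partial_{Y,T}^\alpha b|\le C\exp\Big(-c\,\frac{|Y|^2+T^2}{1+\gamma^2T^2}\Big).
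\end{equation}
The variable $T$ runs over an interval which contains $[-1/\gamma,1/\gamma]$ and is contained in $[-\lambda_j/h,\lambda_j/h]$. For $|T|\le1/\gamma$ the bound \eqref{prod} is a fixed Gaussian. The rest of the region contributes at most $Ch^{-C}e^{-c/h^2}$ to $\iint|b|(1+|Y|+|T|)\,dY\,dT$.

By \eqref{res} the oscillating factors in $\Pi_j$ cancel. Dominated convergence then gives, uniformly in $j$ as $q\to\infty$,
\[
\lambda_jh^{-n-1}I_j\to\iint\exp\Big(-\frac14\sum_l|Y-2TO_j\omega_l|^2\Big)dY\,dT .
\]
The limit is positive and does not depend on $j$. Since $|x-y_j|+|\tau|\le h(|Y|+|T|)$, the second assertion follows from \eqref{prod} as well.
\end{proof}

The error at level $q$ will have size $\ve_q=h_q^{M_q}$. Here $(M_q)$ is a nondecreasing sequence, fixed before $q_0$, with
\begin{equation}\label{M}
M_q\to\infty,\qquad M_q\le q/4,\qquad M_{q+1}-M_q\le1/4 .
\end{equation}
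Until section 5 one may take $M_q=q/4$. For any fixed $a,a'>0$ and $q$ large,
\begin{equation}\label{eps}
\ve_q=O(h^\infty),\qquad\ve_q\le2h^{-1/2}\ve_{q+1},\qquad\sum_{r\ge q}\ve_r^{a}h_r^{-a'}\le2\,\ve_q^{a}h_q^{-a'} .
\end{equation}

Let $A_q=(\ve_q\Lambda_q^3h^{-n-2})^{1/d}$ and $c_j=\mu\,m!\,(m+1)!$. To a function $f_q\in L^1(\R^n\times[0,1])$ we associate the free solution
\begin{equation}\label{W}
W_q=\sum_{j\in J_q}\Big(B_jw_{j,0}+A_q\sum_{l=1}^{d-1}w_{j,l}\Big),\qquad c_jB_jA_q^{d-1}I_j=-\int_{Q_j}f_q .
\end{equation}
It is an affine function of $f_q$. Write $W^{(q)}=\sum_{r\ge q}W_r$.

Suppose that $\|f_q\|_{L^1}\le\ve_q$ for all $q$. Then $|B_j|\le A_q$ by Lemma \ref{pack}(ii). From \eqref{env}, \eqref{eps} and Lemma \ref{pack}(i) we obtain, for all $k'$ and $\alpha$,
\begin{equation}\label{Wsize}
\|W^{(q)}\|_{k'}\le Ch^{-C}\ve_q^{1/d},\qquad|\partial_x^\alpha W_q|\le Ch\,\ve_q\jp x^{-n-1}\ \text{ on }\{p\ge q+\tfrac38\}.
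\end{equation}

From now on $N=C_0+3$, where $C_0=(2n+1)d+3L+n+2$.

\begin{proposition}\label{key}
If each $f_q$ is supported in $S_q\times[0,1]$ and $\|f_q\|_{L^1}\le\ve_q$, then
\[
\|\psi_q\N(W^{(q)})+f_q\|_{*,N}\lesssim h\,\ve_q .
\]
\end{proposition}

\begin{proof}
Let $\phi$ be an $N$-test function. Expand $\N(W^{(q)})$ into products of $d$ packets, $m$ of them conjugated. Each product is $e^{i\Xi\cdot x}$ times a product of envelopes and a unimodular function of $t$. Here $\Xi$ is as in Lemma \ref{sidon}, with $\sum v_l^j=1$. So either the product is some $\Pi_j$, or $|\Xi|\ge h^{-d-1}$.

In the second case we integrate by parts $N$ times in $x$ against $\psi_q\phi$. By \eqref{env} the integral is $\lesssim h^{(d+1)N}\prod h_r^{-N}$, where $r$ runs over the levels of the $d$ factors. By \eqref{eps}, the sum of all these terms is
\begin{equation}\label{nonres}
\lesssim h^{(d+1)N}\Big(\sum_{r\ge q}A_rh_r^{-2n-1-N}\Big)^d\le Ch^{N-C_0}\ve_q .
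\end{equation}

For $j\in J_r$, the product $\Pi_j$ appears with coefficient $c_jB_jA_r^{d-1}$. By \eqref{W} and Lemma \ref{pack}(ii), these terms contribute
\[
-\sum_{r\ge q}\sum_{j\in J_r}\Big(\int_{Q_j}f_r\Big)\Big((\psi_q\phi)(y_j,s_j)+O(q^2h_r)\Big)=-\sum_{j\in J_q}\phi(y_j,s_j)\int_{Q_j}f_q+O(q^2h\,\ve_q).
\]
Finally, the last sum differs from $\iint f_q\phi$ by at most $Ch\ve_q$. Indeed, $\phi$ varies by at most $Ch$ on each $Q_j$, and $|\phi|\le h$ outside $[-h^{-1},h^{-1}]^n$.
\end{proof}

\section{Proof of Theorem \ref{main}: Fixed point and conclusion}

Let $\mathcal B$ be the Banach space of sequences $X=(z_q,f_q)_{q\ge q_0}$ with $z_q,f_q\in C([0,1]:H^k)$, $\supp f_q\subset S_q\times[0,1]$, $f_{q_0}=0$, and
\[
\|X\|=\sup_q\Big\{\ve_q^{-4/5}\|z_q\|_k+\ve_q^{-1}\big(\|f_q\|_k+\|f_q\|_{L^1}\big)\Big\}<\infty .
\]
Terms of level less than $q_0$ are understood to be zero. Given $X$, define $W_q$ by \eqref{W} and put
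\begin{equation}\label{u}
u_q=(1-\zeta_{q+1})(W_q+z_q),\qquad u=\sum_qu_q,\qquad F_q=\psi_q\N(u)+f_q .
\end{equation}
Clearly $u=0$ on $\{p=\infty\}$. Define $\mathcal TX=(z_q',f_q')$ by $f'_{q_0}=0$ and
\begin{equation}\label{T}
z_q'=G_qF_q,\qquad f'_{q+1}=[\Delta,\zeta_{q+1}]\,(W_q+z_q').
\end{equation}

\subsection*{Existence of a fixed point}
Let $\|X\|\le1$. The functions $u_r$ with $r\le q-2$ vanish on $\supp\psi_q$. On this set, therefore, $u=W^{(q)}+\rho_q$, where
\begin{equation}\label{rho}
\rho_q=(\zeta_{q-5/8}-\zeta_q)W_{q-1}+\sum_{r\ge q-1}(1-\zeta_{r+1})z_r .
\end{equation}
By \eqref{eps} and the second bound in \eqref{Wsize}, $\|\rho_q\|_k\le Ch^{-C}\ve_q^{4/5}$. Since $H^k$ is an algebra contained in $L^\infty$,
\[
\|F_q\|_k\le Ch^{-C}\ve_q,\qquad\|\psi_q(\N(u)-\N(W^{(q)}))\|_{L^\infty}\le Ch^{-C}\ve_q^{2/3+4/5}\le Ch\,\ve_q .
\]
Proposition \ref{key} now gives $\|F_q\|_{*,N}\lesssim h\ve_q$. From Lemma \ref{green}, \eqref{eps} and \eqref{Wsize} we conclude that, for all $\alpha$,
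\begin{equation}\label{gain}
\|z_q'\|_k\le Ch^{-C}\ve_q,\qquad|\partial_x^\alpha f'_{q+1}|\lesssim h\,\ve_q\jp x^{-n-1}\le2h^{1/2}\ve_{q+1}\jp x^{-n-1}.
\end{equation}
Also $f'_{q+1}$ is supported in $S_{q+1}\times[0,1]$. It is continuous in $t$ with values in $H^{k-1}$ and bounded in $H^{k+1}$, hence continuous in $H^k$. So $\mathcal T$ maps the unit ball of $\mathcal B$ into a ball of radius $\epsilon_0$, where $\epsilon_0\to0$ as $q_0\to\infty$.

On any real line in $\mathcal B$, the map $\mathcal T$ is a polynomial of degree at most $d$. Apply Markov's inequality on segments of length $1$ centered at points of $\{\|X\|\le\frac12\}$. It shows that $\mathcal T$ has Lipschitz constant at most $2d^2\epsilon_0$ on this ball. For $q_0$ large, $\mathcal T$ is therefore a contraction of this ball. Let $X$ be its fixed point.

\subsection*{The equation}
We have $P(W_q+z_q)=F_q$, and $\zeta_{q+1}=0$ on $\supp F_q$. Hence
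\[
Pu_q=F_q-f_{q+1}=\psi_q\N(u)+f_q-f_{q+1}.
\]
Summing in $q$ gives $Pu=\N(u)$. Moreover $u\in C([0,1]:H^k)$ and $\|u\|_k\le Ch_{q_0}^{-C}\ve_{q_0}^{1/d}$, which is less than $\epsilon$ for $q_0$ large.

\subsection*{The solution is not zero}
Let $q=q_0$ and $w=w_{j,1}$ for some $j\in J_q$. By Lemma \ref{sidon}, the frequency of every other packet is at distance at least $h^{-d-1}$ from that of $w$. Integrating by parts as in \eqref{nonres}, we get at each time
\[
\Big|\int W^{(q)}\overline w\,dx\Big|\ge cA_qh^n-CA_qh^{(d-1)N-2n-1}\ge c\,h^n\ve_q^{1/3}.
\]
On the other hand $\|u-W^{(q)}\|_0\le C\ve_q^{1/2}$. So $u\not\equiv0$ if $q_0$ is large.

\subsection*{Smoothness}
Let $K_q=(1-\zeta_{q+1})G_q\psi_q$ and $u^{(q)}=\sum_{r\ge q-1}u_r$. Then
\[
u_q=(1-\zeta_{q+1})(W_q+G_qf_q)+K_q\N(u^{(q)}).
\]
By \eqref{Wsize} and \eqref{gain}, the first term is $O(q^{-\infty})$ in every norm $\|\cdot\|_{k'}$. We show by induction on $k'\ge k$ that $\|u_q\|_{k'}=O(q^{-\infty})$. This is known for $k'=k$. Assume it for $k'$.

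Let $|\alpha|=k'$, and let $D$ be a difference quotient in one space variable. Put $Y_q=\|D\partial^\alpha u_q\|_0$ and $Y=\sum Y_q<\infty$. The operator $K_q$ is the sum of the $O(q^{2n})$ operators $(1-\zeta_{q+1})E_\iota\chi_\iota\psi_q$, and $E_\iota$ commutes with $D\partial^\alpha$. Expand $D\partial^\alpha K_q\N(u^{(q)})$ by Leibniz' rule.

Consider a term in which no single factor $u^{(q)}$ or $\overline{u^{(q)}}$ receives all $k'+1$ derivatives. Then one factor receives at most $k'$, and each of the others at most $(k'+1)/2<k'-n/2$. Such a term is $O(q^{-\infty})$, uniformly in the step of $D$. Hence
\[
Y_q\le O(q^{-\infty})+C_1q^{2n}\|u^{(q)}\|_{L^\infty}^{2m}\,Y,
\]
where $C_1$ does not depend on $k'$.

Since $\|u^{(q)}\|_k\le Ch^{-C}\ve_q^{1/d}$, we may fix $q_0$, independently of $k'$, so that $C_1\sum_qq^{2n}\|u^{(q)}\|^{2m}_{L^\infty}\le\frac12$. Then $Y=O(1)$ and $Y_q=O(q^{-\infty})$, uniformly in the step. This completes the induction.

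Thus $u$ is bounded in every $H^{k'}$. By interpolation and the equation, $u\in C^\infty([0,1]:H^\infty)$. Theorem \ref{main} is proved for $(n,m)\neq(2,1)$. \qed

\section{Proof of Theorem \ref{main}: The cubic equation in the plane}

Now $n=2$ and $m=1$, and we take $d=5$. For $\omega_0,\dots,\omega_4\in\R^2$ and $\omega_5=0$, let
\begin{equation}\label{amp}
\mathcal M(\omega)=\sum_{o\in\{1,3,5\}}\ \sum_{\{a,b\}\subset\{0,2,4\}}\frac1{(\omega_a-\omega_o)\cdot(\omega_b-\omega_o)},
\end{equation}
the inner sum being over the three pairs. Let $\omega^0$ be a configuration of five points on the horizontal axis, given by Lemma \ref{conf} with $m=2$. The next lemma is proved in the Appendix.

\begin{lemma}\label{tiltl}
For large $q$ there is $\omega^q\in(\R^2)^5$ which satisfies \eqref{res}, with $|\omega^q-\omega^0|\le Cq^{-3}$ and $|\mathcal M(\omega^q)|\ge q^{-C}$.
\end{lemma}

At level $q$ we use $\omega^q$, and $O_j$ is a rotation which takes the horizontal axis to $\nu_j^\perp$. Then \eqref{tilt} holds, and Lemmas \ref{sidon} and \ref{pack} keep their proofs. In \eqref{W} we take
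\[
c_j=-2\lambda_j^{-2}\mathcal M(\omega^q).
\]
The factor $\Lambda_q^3$ in the definition of $A_q$ ensures that $|B_j|\le A_q$ and \eqref{Wsize} still hold. Below, $\|f_q\|_{L^1}\le\ve_q$ and $\supp f_q\subset S_q\times[0,1]$.

\subsection*{The cubic terms}
Let $W'=\sum_{q\le r\le4q}W_r$. The expansion of $\N(W')$ has at most $Ch^{-60}$ terms, with coefficients of modulus at most $1$. By Lemma \ref{sidon} each term has frequency $|\Xi|\ge h^{-6}$, while each derivative of an envelope costs at most $h^{-4}$. Hence, for every $N'$,
\[
\|\psi_q\N(W')\|_{*,N'}\lesssim h^{2N'-60},
\]
with constants independent of $(M_q)$ and $q_0$.

By Lemma \ref{green}(ii) there is then a sequence $D_q=O(h^\infty)$, independent of $(M_q)$ and $q_0$, such that $|\partial_x^\alpha G_q\psi_q\N(W')|\le D_q\jp x^{-3}$ on $\{p>q+1\}$ for $|\alpha|\le k+2$. We choose $(M_q)$, subject to \eqref{M}, to grow so slowly that $D_q\le h\ve_q$ for large $q$.

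Since $\ve_{4q}\le\ve_q^4$, we have $|\N(W^{(q)})-\N(W')|\le Ch^{-C}\ve_q^{6/5}$. Therefore
\begin{equation}\label{cubic}
|\partial_x^\alpha G_q\psi_q\N(W^{(q)})|\lesssim h\,\ve_q\jp x^{-3}\qquad\text{on }\{p>q+1\},\quad|\alpha|\le k+2 .
\end{equation}

\subsection*{The quintic terms}
With $K_r$ as in section 4, let
\[
Z_q=\sum_{r\ge q-1}K_r\N(W^{(r)}),\qquad\mathcal Q_q=\mu\big(2|W^{(q)}|^2Z_q+(W^{(q)})^2\,\overline{Z_q}\big).
\]
Then $\|Z_q\|_k\le Ch^{-C}\ve_q^{3/5}$. We claim that
\begin{equation}\label{quintic}
\|\psi_q\mathcal Q_q+f_q\|_{*,N}\lesssim h\,\ve_q .
\end{equation}

Each term of $\mathcal Q_q$ contains five packets, three of them inside some $K_r$. Its total frequency $\Xi$ is a sum with three plus signs and two minus signs. Modulation commutes with multiplications and translates Fourier multipliers. Hence $e^{-i\Xi'\cdot x}K_re^{i\Xi'\cdot x}$ is bounded for $\|\cdot\|_N$ by $Cr^C$, uniformly in $\Xi'$. The terms with $|\Xi|\ge h_{q-1}^{-6}$ can therefore be integrated by parts as in \eqref{nonres}. The presence of level $q-1$ and of the factors $r^C$ costs at most $h^{-2}$. So these terms contribute $\lesssim h^{N-C_0-2}\ve_q=h\ve_q$.

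By Lemma \ref{sidon}, each remaining term consists of the five factors of some $\Pi_j$. Let $q'\ge q$ be the level of $j$. In the next two paragraphs $h$ and $\lesssim$ refer to level $q'$, and $\lambda=\lambda_j$. The operator $K_r$, with $q-1\le r\le q'$, acts on
\[
U=w_{j,a}w_{j,b}\overline{w_{j,o}}=e^{i\Theta}\tilde b,
\]
where $a,b,o$ are distinct, $\Theta$ is affine and $\tilde b$ is a product of envelopes. We have $Pe^{i\Theta}=e^{i\Theta}(\Omega+\mathcal L)$ as operators, with
\[
\Omega=-2(\xi_{j,a}-\xi_{j,o})\cdot(\xi_{j,b}-\xi_{j,o}),\qquad|\Omega|\ge c\lambda^2,\qquad\mathcal L=i\partial_t+2i\nabla\Theta\cdot\nabla+\Delta .
\]
Let $\chi=\chi_\iota\psi_r$ and $g=e^{i\Theta}(\Omega^{-1}-\Omega^{-2}\mathcal L)(\chi\tilde b)$. Then $Pg=\chi U-\Omega^{-2}e^{i\Theta}\mathcal L^2(\chi\tilde b)$, while
\[
E_\iota Pg=g-e^{it\Delta}\vartheta_\iota(D)g(0)-e^{i(t-1)\Delta}(1-\vartheta_\iota(D))g(1).
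\]

By \eqref{prod}, $g(0)$ and $g(1)$ are $O(h^\infty)$ in $L^2$, and
\[
\|\mathcal L(\chi\tilde b)\|_0\lesssim\frac\lambda h\,h^{n/2},\qquad\|\mathcal L^2(\chi\tilde b)\|_{L^1_tL^2_x}\lesssim\Big(\frac\lambda h\Big)^2\frac h\lambda\,h^{n/2}.
\]
Summing in $\iota$ and using $(1-\zeta_{r+1})\psi_r=\psi_r$, we obtain
\[
\|K_rU-\Omega^{-1}\psi_rU\|_0\lesssim\gamma\lambda^{-2}h^{n/2},\qquad\gamma=1/(h\lambda)\le h .
\]
Again by \eqref{prod}, the product of the two outer packets has $L^1_tL^2_x$ norm at most $Ch^{n/2+1}/\lambda$. So replacing $K_rU$ by $\Omega^{-1}\psi_rU$ causes an error $\lesssim h\,|c_jI_j|$ in $L^1$, before multiplication by the amplitude $B_jA_{q'}^4$. By \eqref{W}, these errors add up to at most $Cq^Ch_q\ve_q$.

It remains to compute the coefficient of $\Pi_j$ after this replacement. The term $2\mu|W^{(q)}|^2Z_q$ gives $4\mu^2/\Omega$ for each $o\in\{1,3\}$ and each pair $\{a,b\}\subset\{0,2,4\}$. The term $\mu(W^{(q)})^2\overline{Z_q}$ gives $4\mu^2/\Omega$ for each such pair. There the inner packets are $w_{j,1}$, $w_{j,3}$ and the conjugate of the remaining even one, so that $\Omega=-2\xi_{j,a}\cdot\xi_{j,b}$ by \eqref{res}. The total is $-2\lambda_j^{-2}\mathcal M(\omega^{q'})=c_j$.

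Thus the main terms are $c_jB_jA_{q'}^4\Pi_j\sum_{r=q-1}^{q'}\psi_r$. At $y_j$, the function $\psi_q\sum_r\psi_r$ equals $1$ if $q'=q$ and $0$ otherwise. The end of the proof of Proposition \ref{key} now yields \eqref{quintic}.

\subsection*{Conclusion}
We use the space $\mathcal B$ for the unknowns $(\tilde z_q,f_q)$, and set
\[
z_q=G_q\psi_q\N(W^{(q)})+\tilde z_q .
\]
Define $u$ and $F_q$ by \eqref{u}, and let $\tilde F_q=F_q-\psi_q\N(W^{(q)})$. The map $\mathcal T$ is now given by $\tilde z_q'=G_q\tilde F_q$, with $f'_{q+1}$ as in \eqref{T}.

On the unit ball, \eqref{rho} gives $\|\rho_q-Z_q\|_k\le Ch^{-C}\ve_q^{4/5}$. Hence
\[
\|\tilde F_q-\psi_q\mathcal Q_q-f_q\|_k\le Ch^{-C}\ve_q^{6/5}.
\]
It follows that $\|\tilde F_q\|_k\le Ch^{-C}\ve_q$ and, by \eqref{quintic}, that $\|\tilde F_q\|_{*,N}\lesssim h\ve_q$. Together with \eqref{cubic}, this gives \eqref{gain} for $\tilde z_q'$ and for $|\alpha|\le k+1$. For larger $\alpha$, Lemma \ref{green}(ii) and $\|F_q\|_{L^\infty}=O(h^\infty)$ give $\|f'_{q+1}\|_{k'}=O(q^{-\infty})$.

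On real lines $\mathcal T$ is a polynomial of degree at most $9$, so it again has a fixed point. There $z_q=G_qF_q$ and $\|z_q\|_k\le C\ve_q^{1/2}$. The last three steps of section 4 apply without change. \qed

\section{Proof of Corollaries \ref{c1}, \ref{c2} and \ref{c3}}

\begin{proof}[Proof of Corollary \ref{c1}]
If $u$ is given by Theorem \ref{main}, then $T^{-1/2m}u(x/\sqrt T,t/T)$ is a solution which vanishes in $\Gamma_\theta\times[0,T]$. A translate of $\Gamma_\theta$ contains $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Theorem B shows that (a) implies (b). Taking one of the solutions to be zero, (b) implies (c). By Theorem \ref{main}, (c) implies (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Take $u$ from Theorem \ref{main} and $V=-\mu|u|^{2m}$. Since $u([0,1])$ is compact in $H^k$ and $k>n/2$, $V$ tends to zero at infinity uniformly in $t$.
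\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{conf}]
If $m=1$, then $n\ge3$. We take $\omega_0,\omega_2$ orthonormal and $\omega_1=\omega_0+\omega_2$.

If $m\ge2$, we take the $\omega_l$ on a line, so that $\omega\in\R^{2m+1}$. The form $\sum(-1)^l\omega_l^2$ has signature $(m+1,m)$ and is positive at $(1,\dots,1)$. The orthogonal complement of this vector for the form is $H=\{\sum(-1)^l\omega_l=0\}$. So the form has signature $(m,m)$ on $H$. In suitable coordinates on $H$, its null cone is the cone over $S^{m-1}\times S^{m-1}$. This is a connected analytic manifold which spans $H$.

If $v\in\Z^d$ is not a multiple of $v^*$, then $\sum v_l\omega_l$ is a nonzero linear form on $H$. It therefore vanishes only on a null subset of $S^{m-1}\times S^{m-1}$. Choose $\omega$ outside these countably many sets.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tiltl}]
Allow $\omega_5$ to vary, and include it in the sums \eqref{res}. Both \eqref{res} and $\mathcal M$ are then invariant under a common translation of the six points. After centering, \eqref{res} says that the triples $(\omega_0,\omega_2,\omega_4)$ and $(\omega_1,\omega_3,\omega_5)$ have sum zero and the same norm. For a fixed norm, such pairs of triples form a product $S^3\times S^3$.

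For the triples $(e_1,e_1,-2e_1)$ and $(e_2,e_2,-2e_2)$, no denominator in \eqref{amp} vanishes, and
\[
\mathcal M=2\big(\tfrac12-1-1\big)+\big(\tfrac15+\tfrac12+\tfrac12\big)=-\tfrac95 .
\]
Join the centered configuration $\omega^0$ to a dilate of this one by an analytic curve $\omega(\tau)$, moving along a great circle in each factor, with $\omega(0)$ the centered $\omega^0$.

Along the curve, $\mathcal M$ is a quotient of analytic functions and is not identically zero. Its denominators do not vanish at $\tau=0$, because the six points are then distinct and collinear. Hence $|\mathcal M(\omega(\tau))|\ge c\,\tau^C$ for small $\tau>0$. Take $\tau=q^{-3}$ and translate so that $\omega_5=0$.
\end{proof}

\end{document}
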